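\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\bW}{\mathbf W}
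\newcommand{\hT}{\widehat{\mathbf T}}
\newcommand{\kp}{\mathcal P}
\newcommand{\hp}{\widehat{\mathcal P}}
\newcommand{\kh}{\mathcal H}
\newcommand{\kk}{\mathcal K}
\newcommand{\ko}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[A birational categorical Torelli theorem]{A birational categorical Torelli theorem for cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth cubic threefold is determined by any non-zero Verdier quotient of its Kuznetsov component. The proof rests on a classification of the thick subcategories of this component. One of the quotients is the derived category of a division algebra, which is therefore a complete invariant of the threefold.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

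A categorical Torelli theorem recovers a variety from a part of its derived category. The model case is that of a smooth cubic threefold $Y\subset\PP^4$, where
\[
\Db(Y)=\langle\bT_Y,\ko_Y,\ko_Y(1)\rangle .
\]
Answering a question of Kuznetsov \cite{Kuz}, Bernardara, Macr\`i, Mehrotra and Stellari proved in \cite{BMMS} that the triangulated category $\bT_Y$ determines $Y$.

Their theorem has since been reproved and refined (see \cite{PY,BBF,FLZ}). It has also been extended to other hypersurfaces in \cite{HR,Pir,LRZ,LZ}. By the last of these papers it holds, for Fourier--Mukai equivalences, for all smooth Fano hypersurfaces whose degree $d\geq3$ does not divide the number of variables. In all these results the whole Kuznetsov component is given.

One may ask how much of the category is needed. If $U$ is an open subset of a variety $X$, then $\Db(U)$ is a Verdier quotient of $\Db(X)$, and so is the derived category of the function field of $X$. Having a non-zero quotient in common is thus a categorical form of birational equivalence. A smooth projective curve is determined by its function field, and our main result says that $\bT_Y$ behaves in the same way. By a \emph{quotient} of a triangulated category we mean the idempotent completion of its Verdier quotient by an arbitrary thick subcategory.

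\begin{thm}\label{thm:main}
For smooth cubic threefolds $Y$ and $Y'$ the following are equivalent.

{\rm(i)} $Y$ and $Y'$ are isomorphic.

{\rm(ii)} Some non-zero quotient of $\bT_Y$ is equivalent to a quotient of $\bT_{Y'}$.

{\rm(iii)} Some non-zero quotient of $\bT_Y$ admits a fully faithful functor to a quotient of $\bT_{Y'}$.

{\rm(iv)} Some non-zero quotient of $\bT_Y$ is equivalent to a quotient of $\Db(X)$, for some smooth projective threefold $X$ birational to $Y'$.
\end{thm}

The functors are only assumed to be exact and $\CC$-linear, and the thick subcategories need not be finitely generated. The theorem of \cite{BMMS} is the case of (ii) in which both subcategories are zero. By \cite{Kuz}, a $V_{14}$ Fano threefold has the same Kuznetsov component as a cubic threefold birational to it. Hence two $V_{14}$ threefolds are birational if and only if their Kuznetsov components have a non-zero quotient in common. The analogue of Theorem \ref{thm:main} is false for cubic surfaces, and it is also false with subcategories in place of quotients (see Remark \ref{rmk:sharp}).

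The Hom spaces of a quotient are in general infinite dimensional, so that the Euler form and Serre duality are no longer available there. Our starting point is instead a description of all thick subcategories of $\bT_Y$. It is stated in terms of the stability condition $(Z,\kp)$ of Section \ref{subsec:stab}, for which the Serre functor increases phases by $5/3$.

\begin{thm}\label{thm:thick}
{\rm(i)} The thick subcategories $\bN\neq\bT_Y$ are precisely those generated by a set of objects $E_j\in\kp([\alpha,\alpha+\frac13])$, for some $\alpha\in\RR$, such that $\End(E_j)=\CC$ and $\Hom(E_i,E_j)=0$ for $i\neq j$.

{\rm(ii)} If moreover $\bN\neq0$, then $\bT_Y/\bN\cong\Perf(\Lambda)$ for a right hereditary $\CC$-algebra $\Lambda$.
\end{thm}

For example, the ideal sheaves of any set of lines generate a proper thick subcategory. Part (i) is an analogue of the theorem of Elagin and Lunts \cite{EL} on thick subcategories on curves. On a curve every complex is the sum of its shifted cohomology sheaves. This fails in $\bT_Y$, and the main step of our proof is to show that the phases occurring in $\bN$ leave a gap of length at least $2/3$.

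By Theorem \ref{thm:thick} and d\'evissage, passing to a non-zero quotient only kills those classes of Fourier--Mukai kernels which are combinations of exterior products. These act trivially on $H^3(Y)$. On the other hand, a quotient functor sends the diagonal to the diagonal. Together, these two facts give the following statement on intermediate Jacobians, from which we deduce Theorem \ref{thm:main} by the Torelli theorem of \cite{CG}.

\begin{thm}\label{thm:factor}
Let $X$ be a smooth projective threefold with $H^1(X,\ko_X)=H^3(X,\ko_X)=0$. If a non-zero quotient of $\bT_Y$ is equivalent to a quotient of $\Db(X)$, then $J(Y)$ is a direct factor of $J(X)$ as a principally polarized abelian variety. In particular, $X$ is not rational.
\end{thm}

For Fourier--Mukai embeddings of semi-orthogonal components, statements of this kind are due to Bernardara and Tabuada \cite{BT} and to Perry \cite{Per}. The use of the class of the diagonal to study quotients of smooth and proper categories goes back to Efimov \cite{Ef}. We do not know whether $X$ in Theorem \ref{thm:factor} must be birational to $Y$, nor whether every smooth birational model of $Y$ satisfies the hypothesis.

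\medskip

Section \ref{sec:prelim} collects what we need on stability and on Grothendieck groups. The two parts of Theorem \ref{thm:thick} are proved in Sections \ref{sec:thick} and \ref{sec:quot}, and Theorems \ref{thm:factor} and \ref{thm:main} in Section \ref{sec:proof}. In Section \ref{sec:example} we construct a division algebra which plays the role of a function field of $\bT_Y$, and which determines $Y$.

\bigskip

\noindent{\bf Notation.} We work over $\CC$. We fix a smooth cubic threefold $Y$, write $\bT:=\bT_Y$, and denote by $S$ the Serre functor of $\bT$. Except for ind-completions, dg categories are small, pretriangulated and idempotent complete; quotients and tensor products are completed accordingly. Dg functors are quasi-functors. We use the same symbol for a dg category and for its homotopy category. For $I,J\subseteq\RR$ we set $J-I:=\{b-a: a\in I,\ b\in J\}$.

\section{Preliminaries}\label{sec:prelim}

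In this section we normalize the stability condition on $\bT$. We then record the consequences of d\'evissage that will be used in Section \ref{sec:proof}.

\subsection{The stability condition}\label{subsec:stab}

We have $S^3\cong[5]$ by \cite{Kuz}. If $I_l$ is the ideal sheaf of a line, then $[I_l]$, $[SI_l]$ is a basis of the numerical Grothendieck group of $\bT$, in which the Euler form has matrix $\left(\begin{smallmatrix}-1&-1\\0&-1\end{smallmatrix}\right)$ \cite[Prop.\ 2.7]{BMMS}.

Consider the numerical stability condition $(Z,\kp)$ on $\bT$, in the sense of \cite{Br}, constructed in \cite{BLMS}. Its central charge identifies the numerical Grothendieck group with a lattice in $\CC$. Pertusi and Yang \cite{PY} proved that $S$ preserves its $\widetilde{\mathrm{GL}}{}_2^+(\RR)$-orbit, and that the sheaves $I_l$ are stable of the same phase. Since $S$ acts on the lattice with finite order, we can move within the orbit so that it acts on $\CC$ by a rotation. Then $S$ adds a constant to all phases, and $S^3\cong[5]$ gives
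\[
S(\kp(\phi))=\kp(\phi+\tfrac53).
\]
This normalization is also used in \cite{LLPZ}. After rescaling so that $|Z(I_l)|=1$, one checks on the basis above that
\begin{equation}\label{eq:euler}
\chi(E,F)=\tfrac{2}{\sqrt3}\,\mathrm{Im}\bigl(e^{-i\pi/3}\,\overline{Z(E)}\,Z(F)\bigr).
\end{equation}

\begin{lem}\label{lem:basic}
Let $I,J$ be intervals and let $E\in\kp(I)$ and $F\in\kp(J)$ be non-zero.

{\rm(i)} If $J-I$ is disjoint from $[0,\frac53]$, then $\Hom(E,F)=0$.

{\rm(ii)} If $J-I\subseteq(\frac13,\frac43)$, then $\Hom(E,F)\neq0$.
\end{lem}

\begin{proof}
For (i) we may take $E$ and $F$ semistable, and use $\Hom(E,F)\cong\Hom(F,SE)^\vee$. In (ii), formula \eqref{eq:euler} applied to the Harder--Narasimhan factors gives $\chi(E,F)>0$, while $\Hom(E,F[k])=0$ for all even $k\neq0$ by (i).
\end{proof}

\begin{lem}\label{lem:exist}
Every open interval of length $\frac13$ contains the phase of a semistable object.
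\end{lem}

\begin{proof}
The set of these phases is invariant under $\frac13\ZZ$. If the claim fails, it is therefore a single coset. Take stable objects $A$ and $B$ of phases $\phi$ and $\phi+\frac13$. By Lemma \ref{lem:basic}(ii) there is a non-split triangle $A\to E\to B$. The Harder--Narasimhan factors of $E$ can only have phases $\phi$ and $\phi+\frac13$, so the first factor $E^+$ satisfies $Z(E^+)=Z(B)$. The map $E^+\to B$ is non-zero, as $\Hom(E^+,A)=0$. Since $B$ is stable, it is an isomorphism. This splits the triangle, a contradiction.
\end{proof}

For $c\in\RR$ let $\bA_c:=\kp((c-1,c])$, which is the heart of a bounded $t$-structure. We call $c$ a \emph{lattice phase} if the line $\RR e^{i\pi c}$ contains a non-zero value of $Z$. Lattice phases are dense in $\RR$, and for them $\bA_c$ is noetherian \cite[Prop.\ 5.0.1]{AP}.

\subsection{Localizations and Grothendieck groups}\label{subsec:K}

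A dg functor $q:\bB\to\bC$ is a \emph{localization with kernel $\bN$} if it identifies $\bC$ with the dg quotient of $\bB$ by the thick subcategory $\bN$. We will use the following facts.

\smallskip

(L1) The functor $\Ind(\bB)\to\Ind(\bC)$ has a fully faithful right adjoint with image $\bN^\perp$, and an object of $\bB$ which is left orthogonal to $\bN^\perp$ lies in $\bN$ \cite{Nee}.

(L2) For every $\bD$, the functor $\bD\otimes\bB\to\bD\otimes\bC$ is a localization with kernel $\bD\otimes\bN$ \cite[Prop.\ 1.6.3]{Dr}.

(L3) There is an exact sequence $K_0(\bN)\to K_0(\bB)\to K_0(\bC)\to K_{-1}(\bN)$ \cite{Sch}. If $K_{-1}(\bN)=0$, it follows from \cite[Thm.\ 2.1]{Th} that $q$ is essentially surjective.

\smallskip

By \cite{To}, sending $A\otimes B$ to $\RHom(A,-)\otimes B$ identifies $\bB\op\otimes\bD$ with a full subcategory of the category of continuous dg functors $\Ind(\bB)\to\Ind(\bD)$. If $\bB$ is smooth and proper, this subcategory consists of all dg functors $\bB\to\bD$. For a dg functor $G:\bB\to\bD$, with right adjoint $G^R$ on ind-completions, the functor $G\op\otimes G$ becomes
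\begin{equation}\label{eq:conj}
F\longmapsto G\circ F\circ G^R.
\end{equation}

\begin{definition}
A class in $K_0(\bB\otimes\bD)$ is \emph{decomposable} if it is an integral combination of classes $[A\otimes B]$. A dg category is \emph{elementary} if it is classically generated by a (possibly empty) set of objects $E_j$ such that $\End(E_j)=\CC$, $\Hom(E_i,E_j)=0$ for $i\neq j$, and $\Hom(E_i,E_j[k])=0$ for all $i,j$ and all $k<0$.
\end{definition}

Opposites and tensor products of elementary categories are elementary.

\begin{lem}\label{lem:dev}
Let $\bN$ be elementary and let $\bB$ be an admissible subcategory of $\Db(X)$, with $X$ smooth and projective. Then $K_{-1}(\bB\otimes\bN)=0$, and every class in $K_0(\bB\otimes\bN)$ is decomposable. In particular, $K_{-1}(\bN)=0$.
\end{lem}

\begin{proof}
Both assertions pass to semi-orthogonal components, so we may assume $\bB=\Db(X)$. We use the following theorem of Burklund and Levy \cite[Thm.\ 1.3]{BL}. Suppose that the source of a dg functor has a bounded $t$-structure, and that the image generates the target. Suppose also that the functor is bijective on $\Hom(A,B[k])$ for $A,B$ in the heart and $k\leq0$. Then the target has a bounded $t$-structure, and the functor is an isomorphism on $K_0$.

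By the K\"unneth formula, this applies to the functor
\[
\bigoplus_j\Db(X)\longrightarrow\Db(X)\otimes\bN,\qquad (F_j)\longmapsto\bigoplus_jF_j\otimes E_j,
\]
with the standard $t$-structure on the source. Finally, $K_{-1}$ vanishes for every category with a bounded $t$-structure \cite[Thm.\ 1.1]{AGH}.
\end{proof}

The lemma also applies to $\bB\op$, which derived duality identifies with an admissible subcategory of $\Db(X)$.

Let $\iota:\bT\to\Db(Y)$ be the inclusion. For $F\in\bT\op\otimes\bT$, the functor $\iota F\iota^R$ is a Fourier--Mukai endofunctor of $\Db(Y)$. Its action on odd cohomology defines a homomorphism
\[
h:K_0(\bT\op\otimes\bT)\longrightarrow\End(H^3(Y,\QQ)).
\]

\begin{lem}\label{lem:h}
The map $h$ vanishes on decomposable classes, and $h([\id_\bT])=\id$. Hence $[\id_\bT]$ is not decomposable, and $\bT$ is not elementary.
\end{lem}

\begin{proof}
The object $A\otimes B$ corresponds to the kernel $A^\vee\boxtimes B$, whose Mukai vector has no odd K\"unneth component. The complement of $\bT$ is generated by an exceptional collection, so the class of the kernel of $\iota\iota^R$ differs from $[\ko_\Delta]$ by classes of exterior products. The last assertions follow from $H^3(Y,\QQ)\neq0$ and Lemma \ref{lem:dev}.
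\end{proof}

\section{Thick subcategories}\label{sec:thick}

This section proves Theorem \ref{thm:thick}(i), by comparing the phases that occur in $\bN$ with those that occur in its orthogonal. The orthogonal inside $\bT$ may be zero, so we first extend the notion of phase to $\hT:=\Ind(\bT)$.

\subsection{Phases of ind-objects}

For an interval $I$, let $\hp(I)\subset\hT$ consist of the filtered colimits of objects of $\kp(I)$. For every $t\in\RR$, the pair $\hp((t,\infty))$, $\hp((-\infty,t])$ defines a $t$-structure on $\hT$ whose truncation functors commute with filtered colimits \cite[Prop.\ 2.13]{AGH}. The heart extending $\bA_c$ is $\Ind(\bA_c)$.

We write $M_{>t}\to M\to M_{\leq t}$ for the truncation triangle, and put $M_{(s,t]}:=(M_{>s})_{\leq t}$. This object lies in $\hp((s,t])$. The usual relations between these functors hold on $\bT$, hence on $\hT$.

Objects of $\bT$ are compact, so Lemma \ref{lem:basic}(i) gives
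\begin{equation}\label{eq:van}
\Hom(\kp(I),\hp(J))=0\quad\text{if}\quad (J-I)\cap[0,\tfrac53]=\emptyset.
\end{equation}
In particular, for $E\in\bT$ and $M\in\hT$,
\begin{equation}\label{eq:bounded}
\Hom(E,M)\cong\Hom(E,M_{(s,t]})\quad\text{for } s\ll0\ll t.
\end{equation}
Serre duality $\Hom(E,M)^\vee\cong\Hom(M,SE)$ also extends to all $M\in\hT$, because both sides are cohomological in $M$ and turn sums into products.

Define the \emph{set of phases} of $M\in\hT$ by
\[
\Sigma(M):=\{t\in\RR: M_{(t-\varepsilon,t+\varepsilon]}\neq0\text{ for all }\varepsilon>0\}.
\]
For $M\in\bT$ these are the phases of the Harder--Narasimhan factors. If $[s,t]$ is disjoint from $\Sigma(M)$, then $M_{(s,t]}=0$, by compactness of $[s,t]$. By \eqref{eq:bounded}, $\Sigma(M)$ is therefore non-empty whenever $M\neq0$.

The next lemma refines the observation, used in \cite[Lemma 4.5]{BMMS}, that in homological dimension two the groups $\mathrm{Ext}^1$ between cohomology objects survive in the spectral sequence computing morphisms.

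\begin{lem}\label{lem:slice}
Let $E\in\bT$ and $M\in\hT$ satisfy $\Hom(E,M)=0$. Then $\Hom(E_I,M_{I+r})=0$ for every interval $I=(s,t]$ and every $r\in[\frac23,1]$.
\end{lem}

\begin{proof}
Let $u:E_I\to M_{I+r}$. Since $r\geq\frac23$, \eqref{eq:van} gives
\[
\Hom(E_{\leq s}[-1],M_{I+r})=0,\qquad\Hom(E_{\leq t},M_{>t+r}[1])=0.
\]
So $u$ extends to $E_{\leq t}$, and the extension lifts to a morphism $E_{\leq t}\to M_{>s+r}$. By assumption, the composition $E\to E_{\leq t}\to M_{>s+r}\to M$ is zero. Composing it with $E_{>s}\to E$ and $M\to M_{\leq t+r}$, we find that
\[
E_{>s}\longrightarrow E_I\xrightarrow{\ u\ }M_{I+r}\longrightarrow M_{\leq t+r}
\]
is zero. Since $r\leq1$, \eqref{eq:van} gives
\[
\Hom(E_{>s},M_{\leq s+r}[-1])=0,\qquad\Hom(E_{>t}[1],M_{I+r})=0.
\]
The first equality allows us to cancel the last arrow, and the second to cancel the first arrow. Thus $u=0$.
\end{proof}

\begin{lem}\label{lem:nonvan}
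Let $I,J$ be compact intervals with $J-I\subset(\frac13,1)$. If $E\in\kp(I)$ and $M\in\hp(J)$ are non-zero, then $\Hom(E,M)\neq0$.
\end{lem}

\begin{proof}
Choose a lattice phase $c$ with $\max J<c<\min I+1$. Then $J\subset(c-1,c]$, so $M\in\Ind(\bA_c)$. Take a non-zero morphism to $M$ from an object of $\kp(J)$, and let $F\subseteq M$ be its image. As $\bA_c$ is noetherian, $F$ lies in $\bA_c$. Being a quotient of an object of $\kp(J)$, it has its phases in $[\min J,c]$. Hence $\Hom(E,F)\neq0$ by Lemma \ref{lem:basic}(ii). This space injects into $\Hom(E,M)$, because $c-1<\min I$ implies $\Hom(E,(M/F)[-1])=0$.
\end{proof}

\subsection{A gap in the phases}\label{subsec:gap}

From here to the end of Section \ref{subsec:tilting}, $\bN$ is a thick subcategory with $0\neq\bN\neq\bT$, and $\bN^\perp$ is its right orthogonal in $\hT$. By (L1), $\bN^\perp\neq0$. Let $\Sigma_\bN$ and $\Sigma_\perp$ be the closures of the sets of all phases of objects of $\bN$ and of $\bN^\perp$, respectively. Both are non-empty and invariant under $\ZZ$.

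\begin{prop}\label{prop:gap}
{\rm(i)} If $E\in\bN$, $M\in\bN^\perp$ and $a\in\Sigma(E)$, then $\Sigma(M)$ is disjoint from $[a-\frac13,a)$.

{\rm(ii)} There is $\alpha\in\Sigma_\bN$ such that $\Sigma_\bN\cup\Sigma_\perp\subseteq[\alpha,\alpha+\frac13]+\ZZ$.
\end{prop}

\begin{proof}
(i) Suppose $b\in\Sigma(M)\cap[a-\frac13,a)$. Set $r:=b+1-a\in[\frac23,1)$ and $I:=(a-\varepsilon,a+\varepsilon]$. The objects $E_I$ and $(M[1])_{I+r}$ are non-zero. By Lemma \ref{lem:slice} there is no non-zero morphism from the first to the second. For small $\varepsilon$ this contradicts Lemma \ref{lem:nonvan}.

(ii) We first find a gap common to both sets, and then bound its length.

\smallskip
\noindent{\bf Step 1.} By (i), no element of $\Sigma_\bN-\Sigma_\perp$ lies in $(0,\frac13)$. Pick $a_0\in\Sigma_\bN$ and set
\[
b:=\max\{t\in\Sigma_\perp:t\leq a_0-\tfrac13\},\qquad
\alpha:=\min\{t\in\Sigma_\bN:t\geq b+\tfrac13\}.
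\]
Then $b+\frac13\leq\alpha\leq a_0$. The set $\Sigma_\perp$ is disjoint from $(b,a_0)$, and $\Sigma_\bN$ is disjoint from $(b,\alpha)$. So neither set meets $(b,\alpha)+\ZZ$.

\smallskip
\noindent{\bf Step 2.} It remains to show that $\alpha-b\geq\frac23$. If not, then $\delta:=b+1-\alpha$ lies in $(\frac13,\frac23]$. Let $0<\varepsilon<\frac16$, and put
\[
I:=(b+\varepsilon,\alpha+\varepsilon],\qquad r:=1-2\varepsilon,\qquad\text{so that}\quad I+r=(b+1-\varepsilon,\alpha+1-\varepsilon].
\]
The points $\alpha\in\Sigma_\bN$ and $b+1\in\Sigma_\perp$ are interior to $I$ and $I+r$. Hence there are $E\in\bN$ and $M\in\bN^\perp$ with $E_I\neq0$ and $M_{I+r}\neq0$. By Step 1,
\[
E_I\in\kp([\alpha,\alpha+\varepsilon]),\qquad M_{I+r}\in\hp([b+1-\varepsilon,b+1+\varepsilon]).
\]
The difference of these two intervals is $[\delta-2\varepsilon,\delta+\varepsilon]$, which lies in $(\frac13,1)$ for small $\varepsilon$. Lemma \ref{lem:nonvan} then gives $\Hom(E_I,M_{I+r})\neq0$, contradicting Lemma \ref{lem:slice}.
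\end{proof}

\subsection{The induced $t$-structures}

Fix $\alpha$ as in Proposition \ref{prop:gap}. For $c\in(\alpha+\frac13,\alpha+1)$, consider the $t$-structure on $\hT$ with heart $\Ind(\bA_c)$, and denote its cohomology functors by $\kh^i$. On objects of $\bN$ and of $\bN^\perp$, the truncations do not depend on the choice of $c$.

\begin{prop}\label{prop:trunc}
Both $\bN$ and $\bN^\perp$ are stable under the truncation functors.
\end{prop}

\begin{proof}
Let $E\in\bN$ and $M\in\bN^\perp$. We claim that
\[
\Hom(\kh^i(E),\kh^j(M)[k])=0\quad\text{for all } i,j,k.
\]
This is clear for $k<0$. For $k=1$ it is Lemma \ref{lem:slice}, applied to $E[i]$ and $M[j+1]$ with $I=(c-1,c]$ and $r=1$.

For $k\geq2$, assume $\kh^i(E)\neq0$ and let $a\in[\alpha,\alpha+\frac13]$ be its largest phase. By Proposition \ref{prop:gap}, $\Sigma(M[j])$ is disjoint from $[c-1,a)$. So $\kh^j(M)\in\hp((a-\varepsilon,c])$ for every $\varepsilon>0$, and \eqref{eq:van} applies.

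The spectral sequence computing $\Hom(E,M[n])$ from these groups converges by \eqref{eq:bounded}, and it is now concentrated in $k=0$. Its abutment is zero, so the claim holds for $k=0$ too.

By the claim and \eqref{eq:bounded}, every truncation of $M$ lies in $\bN^\perp$, and every truncation of $E$ is left orthogonal to $\bN^\perp$. The latter lies in $\bN$ by (L1).
\end{proof}

We denote the two hearts by
\[
\bW:=\bN\cap\bA_c,\qquad\bH:=\bN^\perp\cap\Ind(\bA_c).
\]

\begin{proof}[Proof of Theorem \ref{thm:thick}{\rm(i)}]
The zero subcategory corresponds to the empty set, so let $0\neq\bN\neq\bT$. The abelian category $\bW$ is contained in $\kp([\alpha,\alpha+\frac13])$. The central charges of its non-zero objects are thus non-zero lattice points in a cone of angle $\pi/3$, and so $\bW$ has finite length. Representatives $E_j$ of its simple objects generate $\bN$. They satisfy the stated conditions by Schur's lemma.

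Conversely, objects $E_j$ as in the statement lie in a common heart. So they generate an elementary subcategory, which differs from $\bT$ by Lemma \ref{lem:h}.
\end{proof}

\begin{cor}\label{cor:elem}
Every thick subcategory of $\bT$ other than $\bT$ is elementary.\qed
\end{cor}

\section{The quotient categories}\label{sec:quot}

Here we prove Theorem \ref{thm:thick}(ii). As a consequence, exact equivalences out of quotients of $\bT$ can be replaced by dg equivalences.

\subsection{A tilting object}\label{subsec:tilting}

Let $\beta\in[\alpha,\alpha+\frac13]$ be the supremum of the phases of the objects of $\bW$. By Proposition \ref{prop:gap},
\begin{equation}\label{eq:H}
\bH\subseteq\hp((\beta-\varepsilon,\alpha+\tfrac13+\varepsilon])\quad\text{for every }\varepsilon>0.
\end{equation}

\begin{lem}\label{lem:noquot}
If $M\in\bH$ and all phases of $E\in\bT$ are smaller than $\alpha+\frac13$, then $\Hom(M,E)=0$.
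\end{lem}

\begin{proof}
If $\beta=\alpha+\frac13$, this follows from \eqref{eq:H}. Otherwise choose a lattice phase $c\in(\beta+\frac23,\alpha+1)$. A non-zero morphism $M\to E$ factors through $E_{>c-1}\in\bA_c$. Let $F$ be the image and $K$ the kernel of $M\to E_{>c-1}$ in $\Ind(\bA_c)$.

As a subobject of $E_{>c-1}$, the object $F$ lies in $\bA_c$ and has phases smaller than $\alpha+\frac13$. As a quotient of $M$, it has phases at least $\beta$. For $0\neq W\in\bW$, Lemma \ref{lem:basic}(ii) therefore shows that the middle term of the exact sequence
\[
\Hom(W,M[1])\longrightarrow\Hom(W,F[1])\longrightarrow\Hom(W,K[2])
\]
is non-zero. But the first term vanishes since $M\in\bN^\perp$. The last one vanishes by \eqref{eq:van}, since $c+1-\beta>\frac53$. This is a contradiction.
\end{proof}

By Lemma \ref{lem:exist} there is a semistable object $Q$ whose phase $\psi$ lies in $(\alpha-\frac23,\alpha-\frac13)$.

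\begin{prop}\label{prop:tilting}
The object $Q$ classically generates $\bT/\bN$, and $\Hom_{\bT/\bN}(Q,Q[k])=0$ for $k\neq0$. The algebra $\Lambda:=\End_{\bT/\bN}(Q)$ is right hereditary.
\end{prop}

\begin{proof}
{\bf Step 1.} (Generation) The distance between $\psi$ and $\alpha\in\Sigma_\bN$ in $\RR/\ZZ$ is larger than $\frac13$. By Proposition \ref{prop:gap}(ii), no proper thick subcategory of $\bT$ contains both $\bN$ and $Q$.

\smallskip
\noindent{\bf Step 2.} (Projectivity) We have $\Hom(Q,M[k])=0$ for $M\in\bH$ and $k\neq0$. For $k<0$ this follows from \eqref{eq:H}. For $k>0$ the dual space is $\Hom(M,SQ[-k])$. It vanishes by Lemma \ref{lem:noquot}, because $SQ[-k]$ has phase at most $\psi+\frac23<\alpha+\frac13$.

\smallskip
\noindent{\bf Step 3.} (Self-extensions) Choose $c\in(\alpha+\frac13,\psi+1)$, so that $Q\in\bA_c$, and write $\tau$ for the corresponding truncations. Consider the triangle
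\[
Q'\longrightarrow Q\longrightarrow Q'',\qquad Q'\in\Ind(\bN),\quad Q''\in\bN^\perp.
\]
By (L1), $\Hom_{\bT/\bN}(Q,Q[k])=\Hom(Q,Q''[k])$. By Step 2 it suffices to prove that $Q''\in\bH$.

By Proposition \ref{prop:trunc}, $\tau^{\leq0}Q'$ is a filtered colimit of objects $E\in\bN$ with phases at least $\alpha$. For these objects and $k\geq0$ we have $\Hom(E[k],Q')=\Hom(E[k],Q)=0$. So $\Hom(\tau^{\leq0}Q',Q')=0$, which means that $\tau^{\leq0}Q'=0$. The triangle now gives $\tau^{\leq-1}Q''=0$.

On the other side, $\tau^{\geq1}Q''$ lies in $\bN^\perp$, again by Proposition \ref{prop:trunc}. Hence
\[
\Hom(Q'',\tau^{\geq1}Q'')=\Hom(Q,\tau^{\geq1}Q'')=0,
\]
and $\tau^{\geq1}Q''=0$.

\smallskip
\noindent{\bf Step 4.} (Global dimension) By Steps 1 and 3 and \cite{Ke}, the functor $\RHom(Q,-)$ is an equivalence from $\bN^\perp$ to the derived category of right $\Lambda$-modules. By Step 2 it identifies $\bH$ with the category of modules. So we have to show that $\Hom(M',M[2])=0$ for $M,M'\in\bH$.

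Take a lattice phase $c\in(\alpha+\frac13,\alpha+\frac23)$. For $F\in\bA_c$, Lemma \ref{lem:noquot} gives
\[
\Hom(F,M[2])^\vee\cong\Hom(M,SF[-2])=0.
\]
The object $M'\in\Ind(\bA_c)$ is the union of a continuous well-ordered chain of subobjects, starting at $0$, with successive quotients in $\bA_c$. A null-homotopy of a morphism $M'\to M[2]$ can then be constructed along this chain by transfinite induction, since each obstruction lies in one of the groups $\Hom(F,M[2])$.
\end{proof}

By \cite{Ke}, it follows that $\bT/\bN\cong\Perf(\Lambda)$. This completes the proof of Theorem \ref{thm:thick}.

\subsection{Enhancements}

\begin{prop}\label{prop:enh}
Let $\bN\neq\bT$ be a thick subcategory, possibly zero. If a dg category $\bC$ is equivalent to $\bT/\bN$ as a triangulated category, then there is a localization $\bT\to\bC$ with kernel $\bN$.
\end{prop}

\begin{proof}
We have to show that $\bC$ is quasi-equivalent to the dg quotient $\bT/\bN$. If $\bN\neq0$, both have a classical generator with endomorphism algebra $\Lambda$ and no other self-extensions. So both are quasi-equivalent to $\Perf(\Lambda)$, by \cite{Ke}.

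For $\bN=0$ we use \cite[Thm.\ 2.8]{LO}, which says the following. Let $\mathcal R$ be a small linear category and let $\mathbf L\subset\mathrm D(\mathcal R)$ be a localizing subcategory generated by compact objects of $\mathrm D(\mathcal R)$. If there are no morphisms of negative degree in $\mathrm D(\mathcal R)/\mathbf L$ between representable modules, then the category of compact objects of $\mathrm D(\mathcal R)/\mathbf L$ has a unique enhancement.

Take for $\mathcal R$ the full subcategory of the line bundles $\ko_Y(-i)$ with $i\geq3$. By Serre's theorem, $\mathrm D(\mathrm{Qcoh}\,Y)$ is the quotient of $\mathrm D(\mathcal R)$ by the complexes with torsion cohomology, and these are generated by twists of the Koszul complex of the coordinates. In turn, $\hT$ is the quotient of $\mathrm D(\mathrm{Qcoh}\,Y)$ by the subcategory generated by $V:=\ko_Y\oplus\ko_Y(1)$. The object $V\oplus V[1]$ lifts to a compact object of $\mathrm D(\mathcal R)$ by \cite{Nee}. So $\hT=\mathrm D(\mathcal R)/\mathbf L$ with $\mathbf L$ generated by compact objects. The representable modules become the projections of the $\ko_Y(-i)$ to $\bT$. The absence of morphisms of negative degree between these is established in the proof of \cite[Lemma 5.2]{BMMS}.
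\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first lift a localization $\Db(X)\to\bT/\bN$ to a functor with values in $\bT$. We then show that the adjoint of this lift induces an isometric embedding in cohomology.

\subsection{Lifting a localization}

Let $p:\bT\to\bC$ be a localization with $\bC\neq0$. Its kernel $\bN$ is elementary by Corollary \ref{cor:elem}.

\begin{lem}\label{lem:kernel}
Every class in the kernel of $K_0(\bT\op\otimes\bT)\to K_0(\bC\op\otimes\bC)$ is decomposable.
\end{lem}

\begin{proof}
Let $x$ be such a class. By (L2) and (L3), its image in $K_0(\bT\op\otimes\bC)$ comes from $K_0(\bN\op\otimes\bC)$. The category $\bN\op\otimes\bN$ is elementary, so its $K_{-1}$ vanishes. Hence $K_0(\bN\op\otimes\bT)$ surjects onto $K_0(\bN\op\otimes\bC)$.

After subtracting from $x$ a class coming from $K_0(\bN\op\otimes\bT)$, we may therefore assume that $x$ vanishes in $K_0(\bT\op\otimes\bC)$. Then $x$ comes from $K_0(\bT\op\otimes\bN)$. By Lemma \ref{lem:dev}, all classes in $K_0(\bN\op\otimes\bT)$ and $K_0(\bT\op\otimes\bN)$ are decomposable.
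\end{proof}

\begin{prop}\label{prop:lift}
Let $X$ be a smooth projective variety and let $q:\Db(X)\to\bC$ be a localization. Then there is a Fourier--Mukai functor $\Phi:\Db(X)\to\Db(Y)$ such that $\Phi\circ\Phi^R$ acts as the identity on $H^3(Y,\QQ)$.
\end{prop}

\begin{proof}
Write $\bB:=\Db(X)$ and regard $q$ as an object of $\bB\op\otimes\bC$. By Lemma \ref{lem:dev}, $K_{-1}(\bB\op\otimes\bN)=0$. So, by (L2) and (L3), there is a dg functor $G:\bB\to\bT$ with $p\circ G\cong q$.

Consider the object $GG^R=(G\op\otimes G)(\id_\bB)$ of $\bT\op\otimes\bT$. By \eqref{eq:conj}, the images of $GG^R$ and of $\id_\bT$ in $\bC\op\otimes\bC$ are $qq^R$ and $pp^R$. By (L1), both are isomorphic to the identity of $\Ind(\bC)$. Lemma \ref{lem:kernel} now shows that $[GG^R]-[\id_\bT]$ is decomposable, and Lemma \ref{lem:h} gives $h([GG^R])=\id$. We take $\Phi:=\iota\circ G$, which is of Fourier--Mukai type by \cite{To}.
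\end{proof}

\subsection{Intermediate Jacobians}

We recall the following facts from \cite{CG}. A principally polarized abelian variety decomposes uniquely into irreducible factors. For a threefold $X$ as in Theorem \ref{thm:factor}, the product of those factors of $J(X)$ which are not Jacobians of curves is a birational invariant. For a smooth cubic threefold, $J(Y)$ is irreducible, is not a Jacobian, and determines $Y$.

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Let $\bC$ be the given quotient of $\Db(X)$, with its natural enhancement. By Proposition \ref{prop:enh} there is a localization $\bT\to\bC$. So Proposition \ref{prop:lift} gives a functor $\Phi$, with kernel $\kk\in\Db(X\times Y)$.

The odd rational cohomology of both threefolds is concentrated in degree $3$. Hence $\Phi$ acts on it through the K\"unneth component
\[
\gamma\in H^3(X,\QQ)\otimes H^3(Y,\QQ)
\]
of $\ch_3(\kk)$. The kernel of $\Phi^R$ is $\kk^\vee\otimes\mathrm{pr}_X^*\omega_X[3]$. Dualizing and shifting each change the sign of this component, and the twist does not affect it. So $\Phi^R$ acts through the transposed correspondence $\gamma^*$, which is a morphism of Hodge structures, and $\gamma_*\gamma^*=\id$. By the projection formula,
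\[
\int_X\gamma^*a\cup\gamma^*b=\int_Y\gamma_*\gamma^*a\cup b=\int_Ya\cup b\qquad\text{for }a,b\in H^3(Y,\QQ).
\]

We check that $\gamma^*$ is integral. The kernel of $\Phi^R$ induces a map $K^1_{\rm top}(Y)\to K^1_{\rm top}(X)$. By the Riemann--Roch theorem of Atiyah and Hirzebruch, it is compatible with $\gamma^*$ under the Mukai vector (see also \cite[Sect.\ 5]{Per}). Here the Mukai vector of an odd class is just the component of degree $3$ of its Chern character. Up to sign, this is the second Chern class of the corresponding class on the suspension, so it is integral. As $H^*(Y,\ZZ)$ is torsion free, the Atiyah--Hirzebruch spectral sequence of $Y$ degenerates, and every class in $H^3(Y,\ZZ)$ arises in this way.

Thus $\gamma^*$ is an isometric embedding of Hodge structures $H^3(Y,\ZZ)\to H^3(X,\ZZ)/\text{torsion}$. Its image is unimodular, hence an orthogonal direct summand. This says that $J(Y)$ is a principally polarized direct factor of $J(X)$. The irrationality of $X$ follows from the facts recalled above.
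\end{proof}

\subsection{End of the proof}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) of Theorem \ref{thm:main} are clear.

Assume (iii), and let $\bT/\bN\to\bT_{Y'}/\bN'$ be fully faithful, with $\bN\neq\bT$. Then $\bN'\neq\bT_{Y'}$, so $\bN'$ is elementary, and $\bT_{Y'}\to\bT_{Y'}/\bN'$ is essentially surjective by (L3). The essential image $\bC$ of our functor is a thick subcategory. It therefore equals $\bB/\bN'$, where $\bB$ is its preimage in $\bT_{Y'}$. By Proposition \ref{prop:enh} there is a localization $p:\bT\to\bC$.

Suppose $\bB\neq\bT_{Y'}$, so that $\bB$ is elementary. Since $K_{-1}(\bT\op\otimes\bN')=0$, the class $[p]\in K_0(\bT\op\otimes\bC)$ lifts to $K_0(\bT\op\otimes\bB)$. It is thus decomposable, by Lemma \ref{lem:dev}. As $p$ is essentially surjective, $[p]$ is the image of a decomposable class in $K_0(\bT\op\otimes\bT)$. But it is also the image of $[\id_\bT]$. By Lemma \ref{lem:kernel} the class $[\id_\bT]$ is then decomposable, contradicting Lemma \ref{lem:h}. So $\bC$ is a quotient of $\bT_{Y'}$, hence of $\Db(Y')$, and (iv) holds with $X=Y'$.

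Finally, assume (iv). We have $H^i(X,\ko_X)=0$ for $i>0$, so $J(Y)$ is a factor of $J(X)$ by Theorem \ref{thm:factor}. The only irreducible factor of $J(X)$ which is not a Jacobian is $J(Y')$. Therefore $J(Y)\cong J(Y')$ as principally polarized abelian varieties, and $Y\cong Y'$.\qed

\begin{remark}\label{rmk:sharp}
(a) In condition (ii) one cannot replace both Kuznetsov components by the whole derived categories, since these have the derived category of a point as a quotient. For the same reason the theorem fails for the component $\ko^\perp$ of a cubic surface, which has a full exceptional collection.

(b) Quotients cannot be replaced by thick subcategories. Indeed, by Lemma \ref{lem:basic}(i) and $\chi(I_l,I_l)=-1$, the algebra $\mathrm{Ext}^*(I_l,I_l)$ is $\CC\oplus\CC^2[-1]$. For degree reasons it carries no higher products. So the thick subcategory generated by $I_l$ is the same for all cubic threefolds.
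\end{remark}

\section{An example: a division algebra attached to a cubic threefold}\label{sec:example}

The derived category of the function field of a curve is obtained by killing the torsion sheaves, that is, all semistable objects of one phase. We carry out the same construction for $\bT$. Let $\alpha$ be the phase of the ideal sheaves of lines, and let $\bN$ be the thick subcategory generated by $\kp(\alpha)$.

\begin{prop}\label{prop:division}
There is a division algebra $D_Y$ over $\CC$ such that $\bT/\bN\cong\Perf(D_Y)$.
\end{prop}

\begin{proof}
The additive function $-\mathrm{Im}(e^{-i\pi\alpha}Z)$ is non-negative on $\bA_\alpha$, takes discrete values, and vanishes exactly on $\kp(\alpha)$. Hence $\kp(\alpha)$ is a Serre subcategory of $\bA_\alpha$, and $\bA_\alpha/\kp(\alpha)$ is non-zero and of finite length. The category $\bN$ consists of the objects whose cohomology with respect to $\bA_\alpha$ lies in $\kp(\alpha)$. So $\bT/\bN$ has a bounded $t$-structure with heart $\bA_\alpha/\kp(\alpha)$ \cite[Prop.\ 2.20]{AGH}.

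We have $\Sigma_\bN=\alpha+\ZZ$, so we may use this $\alpha$ in Proposition \ref{prop:gap}. The object $Q$ of Proposition \ref{prop:tilting} then lies in $\bA_\alpha$. Thus $\Lambda$ is the endomorphism ring of an object of finite length, and so it is semiprimary. In particular $K_0(\Lambda)\cong\ZZ^s$, where $s\geq1$ is the number of simple $\Lambda$-modules.

We claim that $s=1$. The Chow groups $\mathrm{CH}^i(Y)$ are infinite cyclic for $i=0,1,3$, and $\mathrm{CH}^2(Y)$ is an extension of $\ZZ$ by a divisible group \cite{BS}. Hence $\Hom(K_0(Y),\ZZ)$ has rank at most $4$, and $\Hom(K_0(\bT),\ZZ)$ has rank at most $2$. The class $[I_l]$ is numerically non-trivial, so the homomorphisms vanishing on it form a group of rank at most $1$. The claim follows, because $K_0(\bT)\to K_0(\Lambda)$ is surjective and kills $[I_l]$.

So $\Lambda$ is Morita equivalent to a local right hereditary algebra $D_Y$ with nilpotent radical $\mathfrak r$. The module $\mathfrak r$ is projective, hence free. If it were non-zero it would be faithful, whereas it is annihilated by its last non-zero power. Therefore $\mathfrak r=0$.
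\end{proof}

The algebra $D_Y$ is the endomorphism algebra of any indecomposable object of $\bT/\bN$, so it depends only on $Y$. Theorem \ref{thm:factor} with $X=\PP^3$ shows that $D_Y\neq\CC$, so it is infinite dimensional. Theorem \ref{thm:main} now takes the following form.

\begin{cor}
Two smooth cubic threefolds $Y$ and $Y'$ are isomorphic if and only if the division algebras $D_Y$ and $D_{Y'}$ are isomorphic over $\CC$.\qed
\end{cor}

\end{document}
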